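# A short proof that boundary data determine a Schrödinger potential on any compact Riemannian manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Jiang, Liu and Tao recently proved that the Dirichlet-to-Neumann map determines a smooth potential on any compact connected Riemannian manifold with boundary of dimension at least three. We give a much shorter proof, which also covers bounded measurable potentials. After a conformal change to negative curvature, a single weight continues the mixed Green kernel to the complement of the diagonal. An elementary energy estimate then controls its singularity on the diagonal.

## 1. Introduction

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n$ with nonempty smooth boundary. Let $q$ be a bounded real potential such that $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. The Dirichlet-to-Neumann map is defined by
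$$
\langle\Lambda_{g,q}f,\,v|_{\partial M}\rangle=\int_M\big(\langle\nabla u,\nabla v\rangle+quv\big),\qquad v\in H^1(M),
$$
where $(-\Delta+q)u=0$ and $u|_{\partial M}=f\in H^{1/2}(\partial M)$. All integrals use Riemannian densities.

**Theorem.** *Let $n\ge2$ and $q_1,q_2\in L^\infty(M;\mathbb R)$. Suppose that $0$ is not a Dirichlet eigenvalue of $-\Delta+q_j$ for $j=1,2$. If $\Lambda_{g,q_1}=\Lambda_{g,q_2}$, then $q_1=q_2$.*

### Previous results

The problem originates with Calderón [4]. For $n\ge3$, uniqueness was proved for Euclidean domains by Sylvester and Uhlmann [14]. It was extended to certain conformally product geometries in [7, 8] and to near-Euclidean three-dimensional metrics in [15]. For $n=2$, see [2, 11].

For arbitrary $g$, $n\ge3$ and smooth potentials, the Theorem is due to Chen, Jiang, Liu and Tao [6, Theorem 1.1]. The related problem of determining a smooth metric was solved in a manuscript of OpenAI [13], and a formal verification is announced in [5].

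The proofs in [6] and [13] follow the same scheme. A *mixed Green kernel* is continued locally to a family of shrinking spheres, and the density of its flux is bounded uniformly by a weighted estimate on spherical harmonics. I know of no other proof for general $g$.

### What is new

The Theorem contains [6, Theorem 1.1]. Its extension to bounded potentials appears to be new for general $g$ and $n\ge3$, but the main contribution is the proof.

From [6, 13] I take the mixed kernel and the idea of continuing it across hypersurfaces. The condition in Lemma 2(c), and the idea of splitting a defining function into two Carleman weights, are as in [6, Lemma 3.2]. No result of those papers is used. There are three simplifications.

1. **One global continuation.** After a conformal change, the level sets of one function sweep $M\times M$ down to the diagonal. This replaces the rescaling at a contact point, the successive families of surfaces, and the propagation of equality through $M$.
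2. **A direct local extension.** Left inverses given by the Carleman estimate replace the singular value expansion and the interpolation inequalities.
3. **An energy estimate.** The kernel satisfies an ultrahyperbolic equation for which the tubes around the diagonal are characteristic. One integration by parts and Gronwall's inequality bound its singularity. This replaces the transfer densities, the pseudodifferential calculus and the spherical harmonics.

Boundary determination, Runge approximation and normalization by positive solutions are also not needed.

### Classical tools

Call a smooth real function $\theta$ *subelliptic at $p$* if $\nabla^2\theta(p)$ has positive trace on every tangent 2-plane containing $\nabla\theta(p)$. We allow $\nabla\theta(p)=0$. By compactness of the set of planes, this is an open condition on $p$ and the 2-jet of $\theta$.

**(T1) Regularity and unique continuation** [1]. Let $V$ be bounded and complex. An $L^2_{\rm loc}$ solution of $(-\Delta+V)u=0$ lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$, hence in $C^1$. On a connected domain, it vanishes identically if it vanishes on a nonempty open set.

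**(T2) Carleman estimate** [12, Theorem 8.3.1]. Let $D$ be open and relatively compact in a chart. Suppose $\theta$ is subelliptic and $\nabla\theta\ne0$ at every point of $\overline D$. Then, in $L^2$ norms and for all large $\tau$,
$$
\tau\,\big\|e^{\tau\theta}(|v|+|\nabla v|)\big\|^2\le C\,\|e^{\tau\theta}\Delta v\|^2,\qquad v\in H_0^2(D).\tag{1}
$$

**(T3) Finsler's lemma** [10]. Let $A,B$ be real quadratic forms on a finite-dimensional space. If $A(v)>0$ whenever $v\ne0$ and $B(v)=0$, then $A+\mu B$ is positive definite for some $\mu\in\mathbb R$.

## 2. Preparations

### Passing to a closed manifold

Let $N$ be the double of $M$, with any smooth extension of $g$, and let $E=N\setminus M$. Extend both potentials by the constant $i=\sqrt{-1}$ on $E$, and put $L_j=-\Delta+q_j$.

If $L_ju=0$ on $N$, then $\int_E|u|^2=\operatorname{Im}\int_N\bar u\,L_ju=0$, so $u=0$ by (T1). By the Fredholm alternative, $L_j:H^2(N)\to L^2(N)$ is invertible.

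Given $F\in C_c^\infty(E)$, replace $L_1^{-1}F$ inside $M$ by the solution of $L_2u=0$ with the same boundary values. The resulting function lies in $H^1(N)$. It solves $L_2u=F$ weakly on $N$, because the Dirichlet-to-Neumann maps agree. Thus
$$
q_1=q_2\ \text{ on }E,\qquad L_1^{-1}F=L_2^{-1}F\ \text{ on }E\quad\text{for all }F\in C_c^\infty(E).\tag{2}
$$
From now on we use only (2), the invertibility of $L_j$ and the boundedness of $q_j$.

### A conformal change

Let $\tilde g=e^{2f}g$ and $w=e^{(n-2)f/2}$. Then
$$
e^{-2f}w^{-1}L_j(wv)=(-\Delta_{\tilde g}+\tilde q_j)v,\qquad \tilde q_j=e^{-2f}\big(q_j-w^{-1}\Delta w\big).
$$
So our hypotheses and the desired conclusion are invariant under conformal changes. (Functions without critical points are also used to construct conformal metrics in [16].)

**Lemma 1.** *After a conformal change, there are $\psi\in C^\infty(N)$ and $\kappa,\varepsilon>0$ such that, on the $\varepsilon$-neighborhood of $M$, the sectional curvature is negative and*
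$$
\nabla^2\psi\ge\kappa g,\qquad 0<|\nabla\psi|\le1.
$$

*Proof.* Take a Morse function $\ell\ge0$ on $N$, and move its finitely many critical points into $E$ by a diffeomorphism. Put $f=e^{\lambda\ell}\ge1$ with $\lambda\ge1$. Then $\nabla^2f\ge\lambda^2f\,d\ell\otimes d\ell-C\lambda fg$.

For a 2-plane $\Pi$, let $\top$ and $\perp$ denote components along and orthogonal to $\Pi$. The standard formulas for $\tilde g=e^{2f}g$ give
$$
\begin{aligned}
e^{2f}\,\widetilde{\sec}(\Pi)&=\sec(\Pi)-\operatorname{tr}_\Pi\nabla^2f-|(\nabla f)^\perp|^2\\
&\le C\lambda f-\lambda^2f|(\nabla\ell)^\top|^2-\lambda^2f^2|(\nabla\ell)^\perp|^2
\le C\lambda f-\lambda^2f|\nabla\ell|^2,\\[2pt]
\tilde\nabla^2e^{2f}&=2e^{2f}\big(\nabla^2f+|\nabla f|^2g\big)\ge2e^{2f}\big(\lambda^2f^2|\nabla\ell|^2-C\lambda f\big)g .
\end{aligned}
$$
For large $\lambda$, the first expression is negative and the second positive on $M$, hence near $M$. Let $\psi$ be a small positive multiple of $e^{2f}$. ∎

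We use this metric from now on, and take $\varepsilon$ smaller than its injectivity radius. Give $N\times N$ the product metric, and let $r=r(x,y)$ be the distance from $x$ to $y$.

Suppose $y\in M$ and $0<r<\varepsilon$. Identify $T_yN$ with $T_xN$ by parallel transport along the shortest geodesic, so that $\omega:=\nabla_xr=-\nabla_yr$. Write a tangent vector $U=(U_1,U_2)$ as $U_j=\alpha_j\omega+W_j$ with $W_j\perp\omega$. Then
$$
dr(U)=\alpha_1-\alpha_2,\qquad \nabla^2r(U,U)\ge|W_1-W_2|^2/r.\tag{3}
$$
Indeed, since the curvature is negative, the second variation of length is at least $\int_0^r|W'|^2$, where $W$ is the normal Jacobi field with end values $W_2$ and $W_1$.

### The mixed kernel

Let $G_j(x,y)=G_j(y,x)$ be the kernel of $L_j^{-1}$. We need only a weak form of the usual bound:
$$
|G_j|\le Cr^{3/2-n}.\tag{4}
$$
To recall why it holds for bounded potentials, put $R=(1-\Delta)^{-1}$ and $V=1-q_j$. Then
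$$
L_j^{-1}=\sum_{k=0}^{2l-1}(RV)^kR+(RV)^lL_j^{-1}(VR)^l.
$$
The kernel of $R$ satisfies (4), and this bound is preserved under composition. For large $l$, the last term maps $L^1$ to $L^\infty$, so its kernel is bounded.

Let $P_1$ be $L_1$ acting in $x$, and let $P_2$ be $L_2$ acting in $y$. A *separate solution* is an $L^2_{\rm loc}$ function $K$ on an open subset of $N\times N$ with $P_1K=P_2K=0$. Since $P_1+P_2$ is a Schrödinger operator on $N\times N$, (T1) applies to separate solutions.

By (2), $G_1=G_2$ on $E\times E$ and $L_1=L_2$ on $E$. Therefore
$$
K(x,y)=\begin{cases}G_1(x,y),&y\in E,\\ G_2(x,y),&x\in E\end{cases}\tag{5}
$$
is a well-defined separate solution on
$$
\Omega_\infty=\{(x,y)\notin M\times M:\ x\ne y\}.
$$
We extend $K$ to all $x\neq y$ in Sections 3 and 4, bound it near the diagonal in Section 5, and conclude in Section 6.

## 3. A global weight

Fix a nonzero $b\in C_c^\infty((\varepsilon/2,\varepsilon))$ with $0\le b\le\kappa/4$. Let $s(t)$ solve
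$$
-s'=\frac st\Big(\frac{s}{s+4}\Big)^2+b(t),\qquad s=0\ \text{ for }t\ge\varepsilon.\tag{6}
$$
As $t$ decreases, $s$ stays nonnegative and the right side is at most $s/t+b$. So $s$ exists on $(0,\infty)$. On $(0,\varepsilon/2]$ we have $s>0$, and $\log(ts)-8/s-8/s^2$ is constant. Hence $ts$ has a positive lower bound there.

Put $h(t)=-\int_t^\infty s$ and
$$
\phi(x,y)=\psi(x)+\psi(y)+h(r(x,y)).
$$
This function is smooth off the diagonal of $N\times N$ and tends to $-\infty$ at the diagonal.

**Lemma 2.** *At a point $(x,y)\in M\times M$ with $x\ne y$, write $\nabla\phi=(\xi_1,\xi_2)$, and let $H$ be the quadratic form $\nabla^2\phi$.*

*(a) $\nabla\phi\ne0$.*

*(b) $H$ has positive trace on every 2-plane contained in $T_xN$ or in $T_yN$.*

*(c) Suppose $\xi_1,\xi_2\ne0$, and put $a=(a_1,a_2)=(\xi_1/|\xi_1|^2,\,-\xi_2/|\xi_2|^2)$. Then $H(a)+H(v)>0$ for all $v=(v_1,v_2)$ with $v_j\perp a_j$ and $|v_j|=|a_j|$.*

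*Proof.* If $r\ge\varepsilon$, then $\phi=\psi(x)+\psi(y)$ locally and all claims follow from Lemma 1. Let $r<\varepsilon$, and write $s=s(r)$, $e_1=\nabla\psi(x)$, $e_2=\nabla\psi(y)$. Then
$$
\xi_1=e_1+s\omega,\qquad \xi_2=e_2-s\omega,\qquad |e_j|\le1 .
$$
Convexity of $\psi$ gives $e_1\cdot\omega>e_2\cdot\omega$. In particular $(\xi_1-\xi_2)\cdot\omega>0$, which proves (a).

For complex $U$, put $H(U)=H(\operatorname{Re}U)+H(\operatorname{Im}U)$. The dot product is extended bilinearly, and $|\cdot|$ is the Hermitian norm. By (3), (6) and $b\le\kappa/4$,
$$
H(U)\ge\frac\kappa2|U|^2+\frac sr\Big(|W_1-W_2|^2-\Big(\frac s{s+4}\Big)^2|\alpha_1-\alpha_2|^2\Big).
$$
So $H(U)>0$ for every $U\neq0$ that satisfies
$$
s\,|\alpha_1-\alpha_2|\le(s+4)\,|W_1-W_2|.\tag{7}
$$

For (b), let $\operatorname{Re}U,\operatorname{Im}U$ be an orthonormal basis of the plane, say with $U_2=0$. Then $U_1\cdot U_1=0$, so $|\alpha_1|^2=|W_1\cdot W_1|\le|W_1|^2$. Thus (7) holds.

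For (c), take $U=a+iv$ and put
$$
\rho_j=|a_j|,\qquad S=\rho_1^2+\rho_2^2,\qquad \beta=|W_1-W_2|,\qquad w=|W_1|+|W_2|.
$$
Here $\alpha_j^2=-W_j\cdot W_j$ and $|\alpha_j|^2+|W_j|^2=2\rho_j^2$. These identities give, in turn,
$$
|\alpha_1^2-\alpha_2^2|\le\beta w,\qquad |\rho_1^2-\rho_2^2|\le\beta w,\qquad w\,|\alpha_1-\alpha_2|\le2S .
$$
Moreover,
$$
\operatorname{Re}(\alpha_1+\alpha_2)=\rho_1^2(s+e_1\cdot\omega)+\rho_2^2(s-e_2\cdot\omega)\ge sS-|\rho_1^2-\rho_2^2|.
$$
Hence $sS\le|\alpha_1+\alpha_2|+\beta w$. Multiplying by $|\alpha_1-\alpha_2|$, we obtain
$$
sS\,|\alpha_1-\alpha_2|\le\beta\,(w+2S).
$$
Finally, $|W_j|\le|v_j|+\rho_j^2|e_j|\le(s+2)\rho_j^2$, because $1/\rho_j=|\xi_j|\le s+1$. So $w\le(s+2)S$, and (7) follows. ∎

**Lemma 3.** *Let $z_0=(x_0,y_0)\in M\times M$ with $x_0\ne y_0$. There are functions $\theta_1,\theta_2$, subelliptic at $x_0,y_0$ respectively, such that $\theta(x,y)=\theta_1(x)+\theta_2(y)$ satisfies $\theta(z_0)=0$, $\nabla\theta(z_0)\ne0$, and*
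$$
\theta(z)<0\quad\text{for all }z\ne z_0\text{ near }z_0\text{ with }\phi(z)\le\phi(z_0).
$$

*Proof.* It suffices to find quadratic forms $H_1,H_2$ on the two factors such that

- $H_j$ has positive trace on every 2-plane containing $\xi_j$;
- $H-H_1\oplus H_2$ is positive definite on $\ker d\phi$.

Indeed, choose $\theta_j$ with value $0$, gradient $\xi_j$ and Hessian $H_j$, and put $\phi_0=\phi-\phi(z_0)$. By (T3) with $B=(d\phi)^2$, the function $\phi_0+C\phi_0^2-\theta$ has a nondegenerate local minimum $0$ at $z_0$ for some $C$. This gives the assertion.

*Case 1: $\xi_1,\xi_2\ne0$.* Then $\ker d\phi=\{ta+v:\ t\in\mathbb R,\ v_j\perp a_j\}$. Put $Q_j=|v_j|^2/|a_j|^2$. By Lemma 2(c), $H(v)+H(a)Q_1>0$ whenever $Q_1=Q_2$ and $v\ne0$. By (T3), there are $\mu_1,\mu_2$ with $\mu_1+\mu_2=H(a)$ such that $H(v)+\mu_1Q_1+\mu_2Q_2$ is positive definite in $v$. Writing $H(\cdot,\cdot)$ for the bilinear form, define
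$$
H_j(ta_j+v_j)=(\mu_j-\delta)t^2+2tH(a,v_j)-(\mu_j-2\delta)Q_j .
$$
Then $H_j(a_j)+H_j(v_j)=\delta$ when $|v_j|=|a_j|$, and
$$
(H-H_1\oplus H_2)(ta+v)=2\delta t^2+H(v)+\sum_j(\mu_j-2\delta)Q_j .
$$
Both requirements hold for small $\delta>0$.

*Case 2: one component vanishes,* say $\xi_1=0$. By Lemma 2(a) we can put $\nu=\xi_2/|\xi_2|$, and $\ker d\phi=T_{x_0}N\oplus\nu^\perp$. Take
$$
H_1(v_1)=H(v_1)-\delta|v_1|^2,\qquad H_2(v_2)=C\big(3(\nu\cdot v_2)^2-|v_2|^2\big).
$$
By Lemma 2(b), the first requirement holds for small $\delta>0$. The second then holds for large $C$. ∎

## 4. Extension to the complement of the diagonal

A weight $\theta_j$ may have a critical point. We handle this with the familiar device of two weights, as in [3].

**Lemma 4.** *Let $\theta$ be subelliptic at $p\in N$. On every sufficiently small ball $D$ about $p$, the function $\theta$ is a uniform limit of continuous functions $\tilde\theta$, each of which satisfies*
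$$
\|e^{\tau\tilde\theta}v\|\le\|e^{\tau\tilde\theta}L_jv\|\qquad\text{for }v\in H_0^2(D),\ j=1,2,\text{ and all large }\tau.\tag{8}
$$

*Proof.* Since $q_j$ is bounded, it suffices to prove (1) for $\tilde\theta$. If $\nabla\theta(p)\ne0$, take $\tilde\theta=\theta$.

Otherwise $\nabla^2\theta(p)$ has a positive eigenvalue, so in suitable coordinates $\partial_1^2\theta\ge c>0$ on $\overline D$. Put
$$
\eta=\partial_1\theta,\qquad \theta_\pm=\theta\pm\delta\eta,\qquad \tilde\theta=\theta+\delta|\eta| .
$$
For small $\delta>0$, both $\theta_\pm$ are subelliptic on $\overline D$, and $\pm\partial_1\theta_\pm\ge\pm\eta+c\delta$. So (T2) applies to $\theta_\pm$ on $D\cap\{\pm\eta>-c\delta/2\}$.

Apply it to $\chi_\pm v$, where $\chi_\pm$ is smooth, equals $1$ for $\pm\eta\ge-c\delta/4$, and vanishes for $\pm\eta\le-c\delta/3$. We have $\theta_\pm\le\tilde\theta$, with equality where $\pm\eta\ge0$. Adding the two estimates therefore gives
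$$
\tau\big\|e^{\tau\tilde\theta}(|v|+|\nabla v|)\big\|^2\le C\big\|e^{\tau\tilde\theta}(|\Delta v|+|v|+|\nabla v|)\big\|^2 .
$$
For large $\tau$, the last two terms are absorbed. ∎

The next proof follows the pattern of Ehrenpreis's proof of the Hartogs theorem [9]: cut off, then correct.

**Lemma 5.** *Let $z_0\in M\times M$ lie off the diagonal, and let $c=\phi(z_0)$. Let $K$ be a separate solution on the part $\{\phi>c\}$ of a neighborhood of $z_0$. Then there is a separate solution on a neighborhood $O$ of $z_0$ that equals $K$ on $O\cap\{\phi>c\}$.*

*Proof. Choice of sets.* Take $\theta$ from Lemma 3. Let $D=D_1\times D_2$ be a product of balls about $z_0$, so small that Lemmas 3 and 4 apply and $K$ is defined on $D\cap\{\phi>c\}$. Fix $\zeta\in C_c^\infty(D)$ equal to $1$ near $z_0$, and put
$$
A_\delta=\operatorname{supp}\zeta\cap\{\phi\le c+\delta\},\qquad A'_\delta=\operatorname{supp}\nabla\zeta\cap\{\phi\le c+\delta\}.
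$$
By Lemma 3, $\sup_{A_0}\theta=0$, $\sup_{A_0'}\theta<0$, and $\theta$ takes positive values arbitrarily near $z_0$. So we can choose a neighborhood $O$ of $z_0$, then a ball $B\subset O$, and then $\delta>0$, such that $\zeta=1$ on $O$, the set $O\cap\{\phi>c\}$ is connected, and
$$
\sup_{A'_\delta}\theta<\inf_O\theta,\qquad \sup_{A_\delta}\theta<\inf_B\theta.\tag{9}
$$
In particular, $\phi>c+\delta$ on $B$. Now replace each $\theta_j$ by an approximant from Lemma 4, close enough to preserve (9).

*Cutting off.* Let $\chi$ be smooth, with $\chi=0$ where $\phi\le c+\delta/2$ and $\chi=1$ where $\phi\ge c+\delta$. Put $f_j=P_j(\chi K)=[P_j,\chi]K\in H^1_{\rm loc}(D)$. Each potential commutes with derivatives in the other variable, so
$$
P_2f_1=[\Delta_y,[\Delta_x,\chi]]K=[\Delta_x,[\Delta_y,\chi]]K=P_1f_2 .
$$
This function is in $L^2_{\rm loc}$, because the double commutator has order two.

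The functions $F_j=\zeta f_j$ are supported in $A_\delta$. Both $P_2F_1$ and $P_1F_2$ lie in $L^2$, and their difference
$$
\Gamma=P_2F_1-P_1F_2
$$
is supported in $A'_\delta$. Elliptic regularity in one variable gives $F_1\in L^2(D_1;H_0^2(D_2))$ and $F_2\in L^2(D_2;H_0^2(D_1))$.

*Correcting.* Let $k$ be a large integer. By (8), the map $L_jv\mapsto v$, for $v\in H_0^2(D_j)$, is a contraction in the norm $\|e^{k\theta_j}\cdot\|$. Extend it to a contraction $T_j^k$ on all of $L^2(D_j)$ by orthogonal projection.

Let $T_j^k$ act in the $j$th variable. It is then a contraction for $\|e^{k\theta}\cdot\|_{L^2(D)}$, and it commutes with the operators acting in the other variable. Put $u_k=T_1^kF_1$ and $v_k=T_2^kF_2$. Since $T_2^kP_2F_1=F_1$ and $T_1^kP_1F_2=F_2$, we have
$$
u_k-v_l=T_1^kT_2^l\Gamma,\qquad P_2u_k-F_2=T_1^k\Gamma,\qquad P_1v_k-F_1=-T_2^k\Gamma .
$$
For $|k-l|\le1$, the weights $e^{k\theta}$ and $e^{l\theta}$ are uniformly comparable. By the first inequality in (9), all three right sides then decay exponentially in $L^2(O)$ as $k\to\infty$.

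Consequently $u_k$ and $v_k$ converge in $L^2(O)$ to one function $u$, and $P_ju=f_j$ on $O$ for $j=1,2$. The bound $\|e^{k\theta}u_k\|\le\|e^{k\theta}F_1\|$ and the second inequality in (9) give $u=0$ on $B$.

Thus $\chi K-u$ is a separate solution on $O$ that equals $K$ on $B$. By (T1), it equals $K$ on $O\cap\{\phi>c\}$. ∎

**Proposition 6.** *The kernel (5) extends to a separate solution on $\{x\ne y\}\subset N\times N$.*

*Proof.* Put $\Omega_c=\Omega_\infty\cup\{\phi>c\}$. Every component of $\{\phi>c\}$ contains a local maximum of $\phi$, which lies in $\Omega_\infty$ by Lemma 2(a). By (T1), $K$ therefore has at most one extension to $\Omega_c$. For large $c$ it has one, since $\Omega_c=\Omega_\infty$.

Let $c$ be the infimum of the levels for which an extension exists. By uniqueness, these extensions combine to an extension $K$ on $\Omega_c$. We must show $c=-\infty$. Suppose not, and let $\Sigma=(M\times M)\cap\{\phi=c\}$. For $z=(x_0,y_0)\in \Sigma$, let $K_z$ be the local extension from Lemma 5.

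We claim that, near $z$, also $K_z=K$ on $\Omega_\infty$. There is nothing to prove if $z$ is interior to $M\times M$, so suppose for instance $x_0\in\partial M$. Take a small product $D=D_1\times D_2$ of coordinate balls about $z$, with each $D_j\cap E$ a half-ball or empty. Then $D\cap\Omega_\infty$ is connected. By Lemma 2(b), $\phi(x_0,\cdot)$ has no local maximum at $y_0$, so $\phi(x_0,y)>c$ for some $y\in D_2$. Moving $x_0$ slightly into $E$ shows that $D\cap\Omega_\infty$ meets $\{\phi>c\}$. The claim follows from (T1).

Choose $\rho_z>0$ such that $K_z$ is defined on $B(z,3\rho_z)$ and equals $K$ on $B(z,3\rho_z)\cap\Omega_c$. Suppose $B(z,\rho_z)$ meets $B(z',\rho_{z'})$, with $\rho_{z'}\le\rho_z$. The second ball lies in $B(z,3\rho_z)$ and meets $\Omega_c$, so $K_z=K_{z'}$ on it by (T1).

Hence $K$ extends to $\Omega_c\cup\bigcup_{z\in \Sigma}B(z,\rho_z)$. By compactness of $M\times M$, this open set contains $\Omega_{c'}$ for some $c'<c$, a contradiction. ∎

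## 5. The energy estimate

**Proposition 7.** *The extended kernel satisfies $\iint_{\{r<t\}}|K|=O(t^{3/2})$ as $t\to0$.*

*Proof.* Put $\Box=\Delta_x-\Delta_y$ and $u=K-G_1$. By (5), $u$ vanishes unless $y\in M$. So Lemma 1 and (3) apply on its support in $\{0<r<\varepsilon\}$. Off the diagonal, $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and the equations for $K$ and $G_1$ give
$$
|\Box u|\le C(|u|+|G_1|).\tag{10}
$$
Let $v$ be the real or imaginary part of $u$. Write $\int_{r=t}$ for integration against $dS/|\nabla r|$, and $\|\cdot\|_t$ for the corresponding $L^2$ norm. The total mass of this measure is $O(t^{n-1})$.

*Geometry.* Let $J$ be the parallel tensor $J(U_1,U_2)=(U_1,-U_2)$, so that $\Box=\operatorname{div}J\nabla$. Put
$$
Y=J\nabla r=(\omega,\omega),\qquad m=\operatorname{div}Y=\Box r .
$$
The flow of $Y$ slides $x$ and $y$ at unit speed along their common geodesic. In particular, $Yr=0$.

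The function $rm=\Box(r^2/2)$ is smooth across the diagonal. It is $O(r^2)$, since $\Delta_x(r^2/2)$ and $\Delta_y(r^2/2)$ both equal $n+O(r^2)$. It is also odd under $x\leftrightarrow y$, so it vanishes to third order. Hence
$$
m=O(r^2),\qquad \nabla m=O(r),\qquad \Box m=O(1).\tag{11}
$$

*A Poincaré inequality.* Let $\sigma=\nabla\psi(x)\cdot\omega$. On the support of $v$, we have $|\sigma|\le1$ and $Y\sigma=\nabla^2\psi(\omega,\omega)\ge\kappa$. Since $Y$ is tangent to all level sets of $r$,
$$
0=\int_{r=t}\operatorname{div}(\sigma v^2Y)=\int_{r=t}\big((Y\sigma+m\sigma)v^2+2\sigma v\,Yv\big).
$$
So there is $t_0\in(0,\varepsilon)$ such that
$$
\|v\|_t\le(4/\kappa)\,\|Yv\|_t\qquad(0<t\le t_0).\tag{12}
$$

*The multiplier identity.* We use the standard Rellich–Morawetz computation. Put $Z=J\nabla v$. The product rule gives
$$
\begin{aligned}
\operatorname{div}\big(2(Yv)Z-\langle Z,\nabla v\rangle Y\big)&=2(Yv)\,\Box v+2\nabla^2r(Z,Z)-m\langle Z,\nabla v\rangle,\\
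\operatorname{div}\big(mvZ-\tfrac12v^2J\nabla m\big)&=mv\,\Box v+m\langle Z,\nabla v\rangle-\tfrac12v^2\,\Box m .
\end{aligned}
$$
Let $X$ be the sum of the two vector fields on the left. Since $\nabla^2r\ge0$ by (3), we get from (11)
$$
\operatorname{div}X\ge-C\big((Yv)^2+v^2+(\Box v)^2\big).
$$
We have $\langle Z,\nabla r\rangle=Yv$ and $\langle Y,\nabla r\rangle=0$. By (11) and (12), after decreasing $t_0$, the flux of $X$ through $\{r=t\}$ is
$$
\int_{r=t}\langle X,\nabla r\rangle=\int_{r=t}\big(2(Yv)^2+mv\,Yv-\tfrac12v^2\,Ym\big)\ge\|Yv\|_t^2\qquad(0<t\le t_0).
$$

*Integration.* Apply the divergence theorem on $\{t<r<t_0\}$ and add the results for the real and imaginary parts. With (10) and (12), this gives
$$
\|Yu\|_t^2\le C+C\int_t^{t_0}\big(\|Yu\|_{t'}^2+\|G_1\|_{t'}^2\big)\,dt' .
$$
By (4), $\|G_1\|_t^2\le Ct^{2-n}$. Gronwall's inequality yields $\|Yu\|_t^2\le Ct^{2-n}$, and then (12) gives $\|K\|_t^2\le Ct^{2-n}$. By Cauchy–Schwarz, $\int_{r=t}|K|\le Ct^{1/2}$. Integrating in $t$ proves the proposition. ∎

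## 6. Proof of the Theorem

By Proposition 7, $K\in L^1(N\times N)$. Define $A,B\in L^1(N)$ by
$$
A(y)=\int_NK(x,y)\,q_1(x)\,dx,\qquad B(x)=\int_NK(x,y)\,q_2(y)\,dy .
$$
By (5), $A=L_1^{-1}q_1=1$ on $E$.

Let $f\in C^\infty(N)$ and $w\in L^\infty(N)$, and put $F(x,y)=(f(x)-f(y))\,w(y)$. Let $\eta_t=\eta(r/t)$, where $\eta\in C_c^\infty((-1,1))$ equals $1$ near $0$. Since $F=O(r)$, we have $|P_1(\eta_tF)|\le C/t$. Since $P_1K=0$ off the diagonal, Proposition 7 gives
$$
\iint K\,P_1F=\iint K\,P_1(\eta_tF)=O(t^{1/2}).
$$
Letting $t\to0$, and then repeating the argument with the variables exchanged, we obtain
$$
\iint K(x,y)\,L_1f(x)\,w(y)=\int Afw,\qquad \iint K(x,y)\,w(x)\,L_2f(y)=\int Bfw .
$$

For smooth $f_1,f_2$, evaluate $\iint K(x,y)\,L_1f_1(x)\,L_2f_2(y)$ by both formulas. This gives $\int Af_1\,L_2f_2=\int Bf_2\,L_1f_1$. Equivalently, $A\,L_2f=L_1(Bf)$ as distributions for every smooth $f$, that is,
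$$
-A\,\Delta f+Aq_2f=-B\,\Delta f-2\langle\nabla B,\nabla f\rangle+(L_1B)f .
$$
The two sides are differential operators in $f$ with distributional coefficients, so their coefficients agree:
$$
A=B,\qquad \nabla B=0,\qquad Aq_2=L_1B .
$$
Since $N$ is connected and $A=1$ on $E$, we have $A=B=1$. Hence $q_2=L_11=q_1$. ∎

## References

1. N. Aronszajn, *A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order*, J. Math. Pures Appl. 36 (1957), 235–249.
2. A. L. Bukhgeim, *Recovering a potential from Cauchy data in the two-dimensional case*, J. Inverse Ill-Posed Probl. 16 (2008), 19–33.
3. N. Burq, *Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel*, Acta Math. 180 (1998), 1–29.
4. A. P. Calderón, *On an inverse boundary value problem*, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., 1980, 65–73.
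5. C. I. Cârstea and L. Oksanen, *Formal proof of an anisotropic Calderón uniqueness theorem*, arXiv:2611.10537.
6. L. Chen, Y. Jiang, H. Liu and L. Tao, *Determining Schrödinger potentials on Riemannian manifolds*, arXiv:2609.18711, version dated October 7, 2026.
7. D. Dos Santos Ferreira, C. E. Kenig, M. Salo and G. Uhlmann, *Limiting Carleman weights and anisotropic inverse problems*, Invent. Math. 178 (2009), 119–171.
8. D. Dos Santos Ferreira, Y. Kurylev, M. Lassas and M. Salo, *The Calderón problem in transversally anisotropic geometries*, J. Eur. Math. Soc. 18 (2016), 2579–2626.
9. L. Ehrenpreis, *A new proof and an extension of Hartogs' theorem*, Bull. Amer. Math. Soc. 67 (1961), 507–509.
10. P. Finsler, *Über das Vorkommen definiter und semidefiniter Formen in Scharen quadratischer Formen*, Comment. Math. Helv. 9 (1936/37), 188–192.
11. C. Guillarmou and L. Tzou, *Calderón inverse problem with partial data on Riemann surfaces*, Duke Math. J. 158 (2011), 83–120.
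12. L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.
13. OpenAI, *Smooth anisotropic uniqueness in the Calderón problem from one boundary patch*, preprint dated September 24, 2026, github.com/openai/math.
14. J. Sylvester and G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987), 153–169.
15. G. Uhlmann and Y. Wang, *The Calderón problem for near-Euclidean metrics*, arXiv:2606.26540.
16. R. Yuan, *Notes on conformal metrics of negative curvature on manifolds with boundary*, arXiv:2308.05979.
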